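\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\Hh}{\widehat H}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{Modes, quasimodes and coherent states}
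\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every smooth Hamiltonian on a quantized compact K\"ahler manifold, we prove that the quasimodes attached to Diophantine invariant tori are true eigenvectors, up to $O(\h^\infty)$. It follows that a squeezed state centered on such a torus stays on it for all time, and that the eigenvectors split into a regular and an irregular family, as conjectured by Percival. We also show that, for almost every Riemannian metric, every non-resonant elliptic closed geodesic carries a quantum limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Squeezed coherent states are a basic tool for comparing quantum and classical motion. Rousseva and Uribe \cite{RU} constructed them on projective spaces by quantum reduction, and proved that they follow the classical flow for bounded times. In general such descriptions end at times of order $\log(1/\h)$; see \cite{CR}, and \cite{Ta} for recent progress. A state centered on a KAM torus is a superposition of quasimodes with errors $O(\h^\infty)$ \cite{CdV,La,Po}, and this controls it for times up to any power of $1/\h$.

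To go further one needs the actual eigenvectors, and Arnold \cite{Ar} observed that a quasimode need not resemble any of them. Percival \cite{Pe} (see also Berry \cite{Be}) nevertheless conjectured that the eigenvectors of a typical system fall into two classes, one living on the invariant tori and the other on the rest of phase space. In this paper we show that for almost every Hamiltonian the quasimodes on invariant tori are modes, and that Percival's splitting takes place.

We first fix the setting. Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, and $\mathcal L\to M$ a Hermitian holomorphic line bundle with curvature $-i\omega$. Put $\h=1/k$ and
\[
\calB_k=H^0(M,\mathcal L^k),\qquad d_k=\dim\calB_k=O(k^n).
\]
To $\psi\in\calB_k$ we attach its Husimi measure $\mu_\psi=|\psi|^2dV$, where $dV=\omega^n/n!$. The Berezin--Toeplitz operator $T(f)$ is defined by $\inner{T(f)\psi}{\psi}=\int f\,d\mu_\psi$. For a real $h\in C^\infty(M)$ we write $\Hh=T(h)$, and $\calB_k(W)$ is the spectral subspace of $\Hh$ for an interval $W$.

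\begin{definition}\label{def:ae}
Fix real smooth functions $e_1,e_2,\ldots$ whose linear span $\calE$ is dense in $C^\infty(M,\bbR)$, and such that $\sum_j\norm{e_j}_{C^r}<\infty$ for all $r$. A property holds for \emph{almost every Hamiltonian} if, for each $h_0\in C^\infty(M,\bbR)$, it holds almost surely for
\[
h=h_0+\sum_j\theta_je_j,
\]
where the $\theta_j$ are independent and uniform in $[-1,1]$.
\end{definition}

The perturbation does not depend on $\h$, and the $e_j$ may tend to zero as fast as one likes. A property of this kind is prevalent in the sense of \cite{HSY}. In particular it holds on a dense subset of $C^\infty(M,\bbR)$.

\subsection{Quasimodes and first results}
Our first theorem assumes nothing about the dynamics.

\begin{theorem}\label{thm:windows}
Almost every Hamiltonian has the following properties:
\begin{enumerate}
\item Let $b\in\calE$ and $\epsilon\in(0,1)$. If $k$ is large, then for every interval $W$ and all unit vectors $v,\psi\in\calB_k(W)$
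\begin{equation}\label{eq:window}
\Big|\int b\,d\mu_v-\int b\,d\mu_\psi\Big|^2\le k^{2n+1+\epsilon}\,|W|^{1-\epsilon}.
\end{equation}
\item Let $\psi_k$ be unit vectors with $\norm{(\Hh-E_k)\psi_k}=O(k^{-s})$ for some $s>2n+1$. Let $u_k$ be any unit eigenvector whose eigenvalue is closest to $E_k$. Then $\mu_{u_k}-\mu_{\psi_k}\to0$ weakly.
\end{enumerate}
\end{theorem}

Thus every quantum limit of sufficiently accurate quasimodes is a quantum limit of eigenvectors. All our later results on $M$ are deduced from \eqref{eq:window}, with no further use of randomness.

\subsection{Invariant tori}
Let $X$ be the Hamilton field of $h$ and $\bbT^n=\bbR^n/2\pi\bbZ^n$. A \emph{Diophantine torus} of $h$ is the image $\Lambda$ of a smooth Lagrangian embedding $\bbT^n\to M$ that carries a constant field $\alpha\cdot\partial_\phi$ to $X$, where
\[
|\alpha\cdot q|\ge c|q|^{-\tau}\qquad\text{for all }q\in\bbZ^n\setminus\{0\}
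\]
for some $c,\tau>0$. We denote by $m_\Lambda$ the unique invariant probability measure on $\Lambda$, and by $\Lambda_\delta$ the $\h^\delta$-neighborhood of $\Lambda$. Our main result is the following.

\begin{theorem}\label{thm:main}
For almost every Hamiltonian, every Diophantine torus $\Lambda$ and all $0<\delta<\delta'<1/2$, there are sets $\calS_k$ of eigenvalues of $\Hh$ with the following properties:
\begin{enumerate}
\item Let $u$ be a unit eigenvector. If its eigenvalue is in $\calS_k$, then
\[
\mu_u(M\setminus\Lambda_\delta)=O(\h^\infty)\qquad\text{and}\qquad \mu_u\to m_\Lambda .
\]
Otherwise $\sup_{\Lambda_{\delta'}}|u|=O(\h^\infty)$. These statements are uniform in $u$.
\item There is $N$ such that, for large $k$, every eigenvalue in $\calS_k$ is simple and at distance at least $\h^N$ from all other eigenvalues. Up to $O(\h^\infty)$, its eigenvector is a joint eigenvector of the quantum actions $J_1,\ldots,J_n$ of Lemma \ref{lem:actions}.
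\item If $\psi_k$ are unit vectors with $(\Hh-E_k)\psi_k=O(\h^\infty)$ and $\mu_{\psi_k}(M\setminus\Lambda_{\delta'})=O(\h^\infty)$, then $\psi_k$ is within $O(\h^\infty)$ of an eigenvector.
\end{enumerate}
\end{theorem}

\begin{remark}
We add three observations.
\begin{enumerate}
\item The exceptional set of Hamiltonians does not depend on $\Lambda$. No twist condition or closeness to an integrable system is assumed, and part (1) concerns all eigenvectors.
\item Joint eigenvectors of the actions are the Bohr--Sommerfeld (or EBK) states; compare \cite{Ch2}. So the Bohr--Sommerfeld rule describes the eigenvectors as well as the eigenvalues.
\item Some Hamiltonians must be excluded. The function $\ell_1^2-\ell_2^2$ on $\bbC\bbP^1$, studied in \cite[\S5.3]{RU}, has a rotational symmetry that exchanges the two circles of a small positive level. There is a basis of eigenvectors with symmetric Husimi measures, and (1) fails.
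\end{enumerate}
\end{remark}

Let us say that unit vectors $\psi_k$ are \emph{centered} at $x$ if, for each $\delta<1/2$, the measure $\mu_{\psi_k}$ has mass $O(\h^\infty)$ outside the ball $B(x,\h^\delta)$. The standard coherent states have this property. So do the normalized squeezed states $\Psi_{A,w}$ of \cite{RU}, by the Gaussian bound and the norm estimate in \S3.2 of that paper. We obtain a propagation theorem with no restriction on time.

\begin{corollary}\label{cor:propagation}
In the situation of Theorem \ref{thm:main}, let $\psi_k$ be centered at a point of $\Lambda$, and let $u_\lambda$ be a unit eigenvector for each $\lambda\in\calS_k$. Then, uniformly in $t\in\bbR$,
\begin{equation}\label{eq:alltime}
e^{-it\Hh/\h}\psi_k=\sum_{\lambda\in\calS_k}e^{-it\lambda/\h}\inner{\psi_k}{u_\lambda}\,u_\lambda+O(\h^\infty).
\end{equation}
In particular, for every $\delta<1/2$ the mass of $e^{-it\Hh/\h}\psi_k$ outside $\Lambda_\delta$ is $O(\h^\infty)$, uniformly in $t\in\bbR$.
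\end{corollary}

\subsection{Regular and irregular eigenvectors}
Let $\nu$ be the normalized volume of $M$, and $\calR$ the union of all Diophantine tori of $h$. This is an analytic set in the sense of descriptive set theory, so it is $\nu$-measurable. By the KAM theorem it has nearly full measure when $h$ is close to a non-degenerate integrable Hamiltonian \cite{Poe}. For $\nu$-almost every $x$, the time averages along the orbit of $x$ converge to a probability measure $m_x$. If $x$ lies on a Diophantine torus $\Lambda$, then $m_x=m_\Lambda$.

\begin{theorem}\label{thm:percival}
For almost every Hamiltonian the following holds. Take any orthonormal eigenbases of the spaces $\calB_k$, with Husimi measures $\mu_1,\ldots,\mu_{d_k}$. Call $i$ \emph{regular} if $\mu_i(\calR)>1/2$, and \emph{irregular} otherwise. Let $F$ be a continuous function on the space of probability measures on $M$, with its weak topology.
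\begin{enumerate}
\item The proportion of regular indices tends to $\nu(\calR)$, and
\[
\frac1{d_k}\sum_i\mu_i(\calR)\,\mu_i(M\setminus\calR)\to0 .
\]
\item The regular eigenvectors are distributed like the tori:
\[
\frac1{d_k}\sum_{i\ \mathrm{regular}}F(\mu_i)\to\int_\calR F(m_x)\,d\nu(x).
\]
\item Suppose that the irregular part of almost every energy level is ergodic, in the sense that $m_x$ is a measurable function of $h(x)$ almost everywhere on $M\setminus\calR$. Then also
\[
\frac1{d_k}\sum_{i\ \mathrm{irregular}}F(\mu_i)\to\int_{M\setminus\calR}F(m_x)\,d\nu(x).
\]
\end{enumerate}
\end{theorem}

In words, all but $o(d_k)$ of the eigenvectors either concentrate on a single torus or have vanishing mass on the union of all the tori. Under the hypothesis of (3), which is part of the usual formulation of Percival's conjecture, those of the second kind equidistribute in the chaotic region.

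\subsection{The Laplacian}
Let $(Y,g_0)$ be a closed Riemannian manifold of dimension $n$. Now let the $e_j$ be smooth functions on $T^*Y$ that are quadratic forms on the fibers. Assume that their span is dense in the space of all such functions, that they are summable in every $C^r$ norm on the unit cosphere bundle, and that $\sum_j\sup|e_j|/|\xi|^2_{g_0}<1$. The phrase \emph{almost every metric} refers to the metrics defined by $|\xi|_g^2=|\xi|^2_{g_0}+\sum\theta_je_j$.

\begin{theorem}\label{thm:laplace}
For almost every metric the following holds. Let $\psi_l$ be unit vectors with
\[
\norm{(\Delta_g-\kappa_l^2)\psi_l}=O(\kappa_l^{-2n}),\qquad \kappa_l\to\infty,
\]
and with semiclassical measure $\mu$ on $S^*Y$. Let $u_l$ be real normalized eigenfunctions whose eigenvalues are closest to $\kappa_l^2$.
\begin{enumerate}
\item Every semiclassical measure $\mu'$ of $(u_l)$ satisfies $\int a\,d\mu'=\int a\,d\mu$ for all smooth fiberwise quadratic $a$. In particular $|u_l|^2$ and $|\psi_l|^2$ have the same weak limit on $Y$.
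\item Suppose that $\mu$ is the invariant measure $m_\Lambda$ on a closed orbit $\Lambda$, or on a Diophantine torus $\Lambda$ that is the graph of a one-form. Then $\mu'=\frac12(m_\Lambda+m_{-\Lambda})$.
\end{enumerate}
\end{theorem}

Ralston \cite{Ra} constructed quasimodes of arbitrarily high order concentrating on any elliptic closed geodesic whose Floquet angles, together with $\pi$, are rationally independent. So for almost every metric, each such geodesic carries the entire mass of a sequence of true eigenfunctions.

\subsection{Earlier work}
The use of a parameter to pass from quasimodes to modes goes back to Hassell's theorem on the stadium \cite{Ha}. Gomes used it to prove a form of Percival's conjecture for almost every mushroom billiard \cite{Go1}, and to show that generic KAM Hamiltonians are not quantum ergodic \cite{Go2}.

The closest result we know is that of Gomes and Hassell \cite{GH}. For almost every member of a one-parameter family of KAM Hamiltonians on a surface, they show that almost every KAM torus has \emph{positive} mass for some quantum limit. We use infinitely many parameters where they use one. In exchange we obtain full concentration and the eigenvectors themselves, for every Diophantine torus and in any dimension.

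Quantum ergodicity for divided phase spaces was studied in \cite{MO,Ga,Ri}, and our proof of Theorem \ref{thm:percival}(3) follows the argument used there. The formulas for level velocities and curvatures in \S2 are those of Pechukas' level dynamics \cite{Pec}. A related way of splitting eigenvalue clusters appears in the work of Dietlein and Elgart on random Schr\"odinger operators \cite{DE}.

\medskip
Here is the plan of the paper. In \S2 we prove Theorems \ref{thm:windows} and \ref{thm:laplace}. Estimate \eqref{eq:window} only involves the fixed functions in $\calE$, and in \S3 we use the Diophantine condition to make it detect concentration at the scale $\h^\delta$. Theorem \ref{thm:main} and its corollary are proved in \S4, and Theorem \ref{thm:percival} in \S5. The quantum actions are constructed in the Appendix.

\section{Level dynamics}

\subsection{One-parameter families}
Let $A(t)$, $|t|\le1$, be a real-analytic family of Hermitian matrices, or of self-adjoint second order elliptic operators with positive principal symbol on a closed manifold. Write $\lambda_1(t)\le\lambda_2(t)\le\cdots$ for the eigenvalues, and $B=A'(t)$. Fix $d\ge2$ and $\epsilon\in(0,1)$, and set
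\[
K(t)=\sup\frac{|\inner{Bv}{v}-\inner{B\psi}{\psi}|^2}{|W|^{1-\epsilon}} .
\]
The supremum is over the intervals $W$ of positive length that contain no $\lambda_i(t)$ with $i>d$, and over unit vectors $v,\psi$ in the spectral subspace of $A(t)$ for $W$.

\begin{lemma}\label{lem:level}
Suppose that $\norm{A''(t)}\le\beta$, and that $\lambda_1,\ldots,\lambda_d$ are bounded by $\beta$ and $\beta$-Lipschitz. Then
\[
\int_{-1}^1K(t)\,dt\le C\,d^2\log d,
\]
where $C$ depends only on $\beta$ and $\epsilon$.
\end{lemma}

\begin{proof}
Outside a finite set of $t$, the eigenvalues $\lambda_1,\ldots,\lambda_d$ have locally constant multiplicities and analytic eigenprojections \cite[Chapters II, VII]{Ka}. For such $t$ choose an orthonormal eigenbasis $(u_i)$ and put $B_{ij}=\inner{Bu_i}{u_j}$. Perturbation theory shows that $B$, compressed to the eigenspace of $\lambda_i$, is the scalar $\lambda_i'$, and that
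\begin{equation}\label{eq:curvature}
\lambda_i''=\inner{A''u_i}{u_i}+2\sum_{\lambda_j\ne\lambda_i}\frac{|B_{ij}|^2}{\lambda_i-\lambda_j}.
\end{equation}
In the sums below, the terms with $\lambda_i=\lambda_j$ have numerator zero and are omitted.

Let $\sigma_m=\lambda_1+\cdots+\lambda_m$ for $m\le d$. This is the minimum of $\sum\inner{A(t)v_i}{v_i}$ over orthonormal $m$-tuples, so $\sigma_m-m\beta t^2/2$ is concave. Since $|\sigma_m'|\le m\beta$, the total variation of $\sigma'_m$ is at most $Cd$.

\emph{Off-diagonal terms.} Summing \eqref{eq:curvature} over $i\le m$ gives
\[
2\sum_{i\le m<j}\frac{|B_{ij}|^2}{\lambda_j-\lambda_i}\le m\beta-\sigma_m'' .
\]
Keep only the terms with $i=m$, sum over $m$ and integrate. We get
\begin{equation}\label{eq:Q1}
\int Q_1\,dt\le Cd^2,\qquad Q_1=\sum_{i<j\le d}\frac{|B_{ij}|^2}{\lambda_j-\lambda_i}.
\end{equation}

\emph{Diagonal terms.} For $i<j\le d$ let $g=\lambda_j-\lambda_i$. Since $\lambda_i=\sigma_i-\sigma_{i-1}$, the total variation of $g'$ is at most $Cd$. For $0<s<1$, an integration by parts gives
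\[
\int (g')^2(g+s)^{\epsilon-1}dt=\frac1\epsilon\int g'\,d\big((g+s)^\epsilon\big)\le Cd .
\]
Let $s\to0$, and sum over the \emph{dyadic} pairs $(i,j)=(p2^l+1,(p+1)2^l+1)$. There are at most $2d$ of them, so
\begin{equation}\label{eq:Q2}
\int Q_2\,dt\le Cd^2,\qquad Q_2=\sum_{(i,j)\text{ dyadic}}\frac{|B_{jj}-B_{ii}|^2}{(\lambda_j-\lambda_i)^{1-\epsilon}}.
\end{equation}

Now consider the block of $(B_{ij})$ corresponding to an interval $W$. Its off-diagonal part has squared Hilbert--Schmidt norm at most $C|W|^{1-\epsilon}Q_1$. The difference of two of its diagonal entries is a sum of $O(\log d)$ distinct dyadic differences within the block. By the Cauchy--Schwarz inequality, its square is at most $C\log d\,|W|^{1-\epsilon}Q_2$. Hence $K\le C(Q_1+Q_2\log d)$, and we conclude by \eqref{eq:Q1} and \eqref{eq:Q2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:windows}}
Fix $j$ and a rational $\epsilon$. Apply the lemma to $\Hh$ as a function of $t=\theta_j$, with $d=d_k$ and $B=T(e_j)$. Since $\norm{T(f)}\le\sup|f|$, the constant $\beta$ can be taken independent of $k$ and of the other parameters. By Fubini's theorem the expectation of $K$ is $O(k^{2n}\log k)$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $K\le k^{2n+1+\epsilon/2}$ for large $k$. There are countably many pairs $(j,\epsilon)$, and (1) follows by taking linear combinations.

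For (2), choose $2n+1<s'<s$ and let $W=[E_k-k^{-s'},E_k+k^{-s'}]$. The projection of $\psi_k$ on $\calB_k(W)$ is $\psi_k+o(1)$, and $u_k\in\calB_k(W)$. For small $\epsilon$ the right-hand side of \eqref{eq:window} tends to zero. Since $\calE$ is dense, (2) follows. \qed

\subsection{Proof of Theorem \ref{thm:laplace}}
Let $\Delta_g$ act on half-densities. In local coordinates it is $-\sum\partial_ag^{ab}\partial_b+V_g$, where $V_g$ is an analytic function of the $2$-jet of $g$. The $g^{ab}$ are affine in $t=\theta_j$. So for $A(t)=\h^2\Delta_g$ the operator $A''$ is bounded, and $B=A'$ has semiclassical principal symbol $e_j$.

Take $d=C_0k^n$, with $C_0$ so large that $\lambda_d>2$ for all $\theta$ and all large $k$. By the min-max principle and Weyl's law, the hypotheses of Lemma \ref{lem:level} hold with a fixed $\beta$. As above, almost surely $K\le k^{2n+1+\epsilon}$ for all $j$, all rational $\epsilon$ and large $k$.

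Put $k=\lfloor\kappa_l\rfloor$. Then $\psi_l$ is a quasimode of $\h^2\Delta_g$ with error $O(\h^{2n+2})$. Projecting it on the interval of radius $\h^{2n+3/2}$ around $\h^2\kappa_l^2$ changes it by $o(1)$. Comparing the projection with $u_l$, we obtain $\int e_j\,d\mu'=\int e_j\,d\mu$ for all $j$. This gives (1), by density.

For a closed orbit, apply (1) to $a=f(y)|\xi|^2$, where $f\ge0$ vanishes exactly on the underlying curve. The invariant measure $\mu'$ is then carried by geodesics contained in this curve, that is, by $\Lambda\cup(-\Lambda)$. For the graph of a one-form $\eta$, the same conclusion follows from $a=|\xi|^2|\eta|^2-\inner{\xi}{\eta}^2$. Finally, $\mu'$ is even in $\xi$ because the $u_l$ are real, and $\pm\Lambda$ are uniquely ergodic. \qed

\section{Symbols along an invariant torus}

From now on $h$ is a Hamiltonian satisfying Theorem \ref{thm:windows}(1), and $\Lambda$ is one of its Diophantine tori. \emph{Negligible} means $O(\h^\infty)$. Estimates on a family of vectors are always uniform over the family.

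\subsection{Preliminaries}
An \emph{observable} is a sequence of operators with an asymptotic expansion $A\sim\sum\h^lT(a_l)$ in operator norm. Its principal symbol is $a_0$. We use two standard facts \cite{BMS,KS,Ch1,MM}.
\begin{enumerate}
\item[(T1)] $T(f)T(g)\sim\sum\h^lT(C_l(f,g))$, where $C_0(f,g)=fg$ and $C_l$ is a bidifferential operator of order at most $l$ in each argument. With the appropriate sign convention for $X$, the observable $\frac i\h[\Hh,T(g)]$ has principal symbol $Xg$.
\item[(T2)] For any orthonormal basis of $\calB_k$, $\sum_i|u_i(x)|^2=(2\pi\h)^{-n}(1+O(\h))$. The unit coherent state $\Phi_x$, which satisfies $|\inner{\psi}{\Phi_x}|^2=|\psi(x)|^2/\sum_i|u_i(x)|^2$, is centered at $x$. Both statements are uniform in $x$.
\end{enumerate}

By Weinstein's theorem, a neighborhood $\calU$ of $\Lambda$ has Darboux coordinates $(\phi,I)\in\bbT^n\times\bbR^n$ in which $\Lambda=\{I=0\}$ and
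\begin{equation}\label{eq:coordinates}
h=E+\alpha\cdot I+O(|I|^2).
\end{equation}
Shrinking $\calU$, we extend the $I_j$ to smooth real functions on $M$. Fix a smooth function $\rho$ on $M$ that equals $|I|^2$ near $\Lambda$ and is positive off $\Lambda$.

We call an observable \emph{flat} if all its coefficients $a_l$ vanish to infinite order on $\Lambda$. By (T1), the flat observables form a self-adjoint two-sided ideal. The next lemma is the quantum Birkhoff normal form, in the version we need. It is proved in the Appendix.

\begin{lemma}\label{lem:actions}
There are observables $J_j$ and $S_j^\pm$, $1\le j\le n$, such that:
\begin{enumerate}
\item the principal symbol of $J_j$ is $I_j+O(|I|^2)$ near $\Lambda$, and that of $S_j^\pm$ has modulus one on $\Lambda$;
\item the observables $[\Hh,J_j]$, $[J_i,J_j]$ and $[J_i,S_j^\pm]\mp\h\delta_{ij}S_j^\pm$ are flat.
\end{enumerate}
\end{lemma}

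Choose a smooth $\chi\ge0$, vanishing near $\Lambda$, such that the principal symbol of
\[
G=\sum_jJ_j^*J_j+T(\chi)
\]
is comparable to $\rho$ on all of $M$. Then $G\ge0$ and $[\Hh,G]$ is flat.

\begin{definition}
Let $0<\delta<1/2$. A family of vectors $v$ of bounded norm is \emph{$\delta$-localized} if $\int\rho^r\,d\mu_v=O(\h^{2\delta r})$ for every $r\ge1$.
\end{definition}

A family with negligible mass outside a neighborhood of $\Lambda$ of radius $C\h^\delta$ is $\delta$-localized. Conversely, by Markov's inequality, a $\delta$-localized family has negligible mass outside $\Lambda_{\delta_0}$ for every $\delta_0<\delta$.

\begin{lemma}\label{lem:localized}
A family of bounded norm is $\delta$-localized if and only if $\inner{G^rv}{v}=O(\h^{2\delta r})$ for all $r$. In that case, for any observable $A$:
\begin{enumerate}
\item $Av$ is $\delta$-localized;
\item $Av$ is negligible if $A$ is flat;
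\item $\norm{Av}=O(\h^{2\delta})$ if the principal symbol of $A$ vanishes to second order on $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $A$ has weight $s$ if each $a_l$ vanishes to order at least $s-2l$ on $\Lambda$. By (T1), weights add under products. If $A$ has weight $2r$, then $|a_l|\le C\rho^{r-l}$ for $l\le r$, and hence
\[
|\inner{Av}{v}|\le C\int(\rho+\h)^r\,d\mu_v .
\]
Applied to $A^*T(\rho^r)A$, $A^*A$ and $G^r$, this gives (1)--(3) and one half of the equivalence. The principal symbol of $G^r$ is at least $c\rho^r$. So Young's inequality gives
\[
\inner{G^rv}{v}\ge\int\big(\tfrac c2\rho^r-C\h^r\big)\,d\mu_v,
\]
which is the other half.
\end{proof}

\subsection{Test functions modulo commutators}
The functions $\rho^r$ are in general not in $\calE$. Approximating them by elements of $\calE$ is not enough, because the error must be small compared with $\rho^r$ itself, which imposes infinitely many conditions along $\Lambda$. The point is that, modulo the range of $X$, only finitely many conditions remain.

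\begin{lemma}\label{lem:cohomological}
Let $f\in C^\infty(M,\bbR)$, $r\ge1$ and $\eta>0$. There are $b\in\calE$ and real smooth functions $g,R$ such that
\[
f=b+Xg+R,\qquad |R|\le\eta\rho^r .
\]
\end{lemma}

\begin{proof}
Expand functions in powers of $I$, with coefficients in $C^\infty(\bbT^n)$. By \eqref{eq:coordinates}, $X$ is $\alpha\cdot\partial_\phi$ plus terms that raise the degree in $I$. By the Diophantine condition, $\alpha\cdot\partial_\phi$ has a continuous inverse on the smooth functions of mean zero. Solve degree by degree up to degree $2r-1$, and multiply by a cutoff equal to one near $\Lambda$. We obtain continuous linear operators $P,\Gamma,R_*$ on $C^\infty(M,\bbR)$ such that
\[
f=Pf+X(\Gamma f)+R_*f .
\]
Here $R_*f$ vanishes to order $2r$ on $\Lambda$, and $Pf$ is the cutoff times a polynomial in $I$ of degree less than $2r$ with constant coefficients. In particular $P$ has finite rank.

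Since $\calE$ is dense, $P(\calE)$ is the whole range of $P$. Let $\sigma$ be a linear right inverse of $P$ with values in $\calE$. Given $b'\in\calE$, put $b=b'+\sigma P(f-b')$. Then $P(f-b)=0$, and $f-b\to0$ in $C^\infty$ as $b'\to f$. Take $g=\Gamma(f-b)$ and $R=R_*(f-b)$. By Taylor's theorem, $|R|\le\eta\rho^r$ once $b'$ is close enough to $f$.
\end{proof}

\begin{proposition}\label{prop:cluster}
Let $w=w_k$ be negligible. The following hold uniformly over intervals $W$ of length at most $w$.
\begin{enumerate}
\item For each $r$ and all unit vectors $v,\psi\in\calB_k(W)$,
\[
\int\rho^r\,d\mu_v\le3\int\rho^r\,d\mu_\psi+O(\h^\infty).
\]
\item If $\calB_k(W)$ contains a $\delta$-localized unit vector, then all its unit vectors are $\delta$-localized. Moreover, the compression of any observable to $\calB_k(W)$ is a scalar up to a negligible error.
\end{enumerate}
\end{proposition}

\begin{proof}
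Let $f$ be real. By Lemma \ref{lem:cohomological} with $\eta=1/4$, and by (T1),
\[
T(f)=T(b_0)+\tfrac i\h[\Hh,T(g_0)]+T(R_0)+\h A_1,
\]
where $A_1$ is a self-adjoint observable. Apply the lemma to the principal symbol of $A_1$, and continue. After $m$ steps we have
\begin{equation}\label{eq:decomposition}
T(f)=\sum_{l<m}\h^lT(b_l)+\tfrac i\h[\Hh,T(g)]+T(R)+O(\h^m).
\end{equation}
Here $b_l\in\calE$, the function $g=\sum\h^lg_l$ is bounded, and $R=\sum\h^lR_l$ satisfies $|R|\le\rho^r/2$ for large $k$.

The compression of the commutator term to $\calB_k(W)$ has norm at most $2\h^{-1}|W|\sup|g|$, which is negligible. By \eqref{eq:window}, each $T(b_l)$ has the same expectation in $v$ and in $\psi$, up to a negligible error. Therefore
\begin{equation}\label{eq:compare}
\Big|\int f\,d\mu_v-\int f\,d\mu_\psi\Big|\le\frac12\int\rho^r\,d\mu_v+\frac12\int\rho^r\,d\mu_\psi+O(\h^m)
\end{equation}
for every $m$. Taking $f=\rho^r$ gives (1), and with it the first claim of (2).

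In the situation of (2), the right-hand side of \eqref{eq:compare} is $O(\h^{2\delta r}+\h^m)$, with $r$ and $m$ arbitrary. So the compression of $T(f)$ is a self-adjoint operator whose numerical range has negligible diameter. It is therefore a scalar up to a negligible error. The case of a general observable follows by linearity.
\end{proof}

\section{Modes and propagation}

\subsection{Localized eigenvectors}
\begin{proposition}\label{prop:span}
For each $\delta\in(0,1/2)$ there is a sum $\calV_\delta$ of eigenspaces of $\Hh$ such that:
\begin{enumerate}
\item the unit eigenvectors in $\calV_\delta$ are $\delta$-localized;
\item if $\delta'>\delta$, every $\delta'$-localized vector is at negligible distance from $\calV_\delta$;
\item if $A$ is an observable and $[\Hh,A]$ is flat, then $Au=\inner{Au}{u}u+O(\h^\infty)$ for the unit eigenvectors $u\in\calV_\delta$.
\end{enumerate}
\end{proposition}

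\begin{proof}
The operator $G$ has at most $d_k$ eigenvalues. So $[\h^{2\delta},2\h^{2\delta}]$ contains an open interval of length $\h^{2\delta}/(d_k+1)$ that is free of them. Let $\Pi$ be the spectral projector of $G$ below this gap. By Lemma \ref{lem:localized}, the unit vectors in the range of $\Pi$ are $\delta$-localized, and so $[\Hh,G]\Pi$ is negligible.

Let $y,z$ be unit eigenvectors of $G$ with eigenvalues $g_y$ below the gap and $g_z$ above it. Then
\[
(g_y-g_z)\inner{\Hh y}{z}=\inner{[\Hh,G]y}{z}.
\]
The dimension $d_k$ and the inverse of the gap are polynomially bounded. Hence $\norm{(1-\Pi)\Hh\Pi}\le w^2$ for some negligible $w>0$.

Let $(\psi_p)$ be an orthonormal basis of the range of $\Pi$ that diagonalizes $\Pi\Hh\Pi$, with eigenvalues $E_p$. Then $\norm{(\Hh-E_p)\psi_p}\le w^2$. So $\psi_p$ is within $w$ of $\calB_k(W_p)$, where $W_p=[E_p-w,E_p+w]$. Define
\[
\calV_\delta=\sum_p\calB_k(W_p).
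\]
Each $\calB_k(W_p)$ contains a $\delta$-localized unit vector, namely the normalized projection of $\psi_p$. Proposition \ref{prop:cluster} now gives (1).

If $v$ is $\delta'$-localized, then for all $r$
\[
\norm{(1-\Pi)v}^2\le\h^{-2\delta r}\inner{G^rv}{v}=O(\h^{2(\delta'-\delta)r}).
\]
Also $\Pi v$ is within $\sqrt{d_k}\,w\norm{v}$ of $\calV_\delta$. This proves (2).

Finally, let $\lambda$ be the eigenvalue of $u$. The vector $(\Hh-\lambda)Au=[\Hh,A]u$ is negligible, say of norm at most $w_1^2$. So $Au$ is within $w_1$ of $\calB_k([\lambda-w_1,\lambda+w_1])$. On this space $A$ compresses to a scalar up to a negligible error, by Proposition \ref{prop:cluster}. This proves (3).
\end{proof}

By (3), each unit eigenvector $u\in\calV_\delta$ has a \emph{label} $a(u)=(\inner{J_ju}{u})_j\in\bbC^n$ with
\begin{equation}\label{eq:label}
J_ju=a_j(u)\,u+O(\h^\infty),\qquad Gu=|a(u)|^2u+O(\h^\infty).
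\end{equation}
By Lemma \ref{lem:localized}, for any $\delta_*\in(0,1/2)$ a family of such eigenvectors is $\delta_*$-localized if and only if $a(u)=O(\h^{\delta_*})$.

\subsection{Separation of the eigenvalues}
\begin{proposition}\label{prop:gap}
Let $\delta_1\in(0,1/2)$. There is $N$ such that, for large $k$, each eigenvalue of $\Hh$ on $\calV_{\delta_1}$ is simple and at distance at least $\h^N$ from all other eigenvalues of $\Hh$.
\end{proposition}

\begin{proof}
Suppose not. Then along a subsequence there are orthonormal eigenvectors $u\in\calV_{\delta_1}$ and $u'$ whose eigenvalues differ by a negligible amount. We will produce from them twice as many states as there is room for near $\Lambda$.

Fix $0<\delta_2<\delta_3<\delta_1$ and put $\ell=\h^{\delta_3}$. By Proposition \ref{prop:cluster}, $u'$ is also $\delta_1$-localized. An eigenvector either belongs to $\calV_{\delta_2}$ or is orthogonal to it, so $u,u'\in\calV_{\delta_2}$ by Proposition \ref{prop:span}(2). By Proposition \ref{prop:cluster} again, $a(u)-a(u')$ is negligible. Note that $a(u)=o(\ell)$.

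Complete $u,u'$ to an orthonormal eigenbasis of $\calV_{\delta_2}$. For $q\in\bbZ^n$ with $|q|\le\ell/(2\h)$, let $F_q$ be the span of the basis vectors $y$ such that
\[
|a(y)-a(u)-\h q|\le\h^2+|q|_1\h^3,\qquad\text{where } |q|_1=\textstyle\sum_j|q_j| .
\]
The right-hand side is at most $2\h^2$, so the $F_q$ are mutually orthogonal. Their basis vectors satisfy $|a(y)|\le\ell$, so they are $\delta_3$-localized, uniformly in $q$. Also $\dim F_0\ge2$.

\emph{Claim: $\dim F_q\ge2$ for all these $q$.} Let $\mathbf 1_j$ be the $j$-th unit vector, and let $q'=q\pm\mathbf 1_j$ be in the same ball, with $|q'|_1=|q|_1+1$. For a basis vector $y$ of $F_q$, the vector $S_j^\pm y$ is $\delta_3$-localized. It is therefore at negligible distance from $\calV_{\delta_2}$. By Lemma \ref{lem:actions} and \eqref{eq:label},
\[
\big(J_i-a_i(y)\mp\h\delta_{ij}\big)S_j^\pm y=O(\h^\infty),\qquad 1\le i\le n .
\]
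Expand $S_j^\pm y$ in the chosen basis and use \eqref{eq:label} for each term. The coefficients are negligible, except on vectors whose label is within $\h^3$ of $a(y)\pm\h\mathbf 1_j$. Thus $S_j^\pm$ maps $F_q$ into $F_{q'}$, up to a negligible operator.

On the other hand, a unit vector $v\in F_q$ has negligible mass outside $\Lambda_{\delta_2}$, and the principal symbol of $S_j^\pm$ has modulus one on $\Lambda$. So $\norm{S_j^\pm v}\ge1/2$. It follows that $\dim F_{q'}\ge\dim F_q$, and the claim follows by induction on $|q|_1$.

Let $\Omega$ be the volume of the ball of radius $\ell/2$ in $\bbR^n$. We have found at least $(2+o(1))\h^{-n}\Omega$ orthonormal vectors $y$. If $y\in F_q$ is one of them, then by (T1), Lemma \ref{lem:localized}(3) and \eqref{eq:label},
\[
\int|I-\h q|^2\,d\mu_y=\sum_j\norm{(T(I_j)-\h q_j)y}^2+O(\h)=o(\ell^2).
\]
So for fixed $\eta>0$, each $\mu_y$ gives mass $1-o(1)$ to the set $\{x\in\calU:|I|\le(1+\eta)\ell/2\}$. This set has volume $(2\pi)^n(1+\eta)^n\Omega$. By (T2),
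\[
\sum_y\mu_y\le(1+o(1))(2\pi\h)^{-n}dV .
\]
Therefore $2\le(1+\eta)^n$, which is false for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:propagation}}
Choose $\delta<\delta_1<\delta'$, and let $\calS_k$ be the spectrum of $\Hh$ on $\calV=\calV_{\delta_1}$.

The unit eigenvectors in $\calV$ are $\delta_1$-localized, so they have negligible mass outside $\Lambda_\delta$. For any unit eigenvector $u$ and any smooth $f$, (T1) gives
\begin{equation}\label{eq:invariance}
\int Xf\,d\mu_u=O(\h).
\end{equation}
So every weak limit of the $\mu_u$ with $u\in\calV$ is an invariant probability measure on $\Lambda$, and hence equals $m_\Lambda$.

The coherent states $\Phi_x$ with $x\in\Lambda_{\delta'}$ are $\delta'$-localized, so they are at negligible distance from $\calV$. If a unit vector $u$ is orthogonal to $\calV$, then $\inner{u}{\Phi_x}$ is negligible, and by (T2) so is $|u(x)|$. This proves (1). Part (2) is Proposition \ref{prop:gap} together with \eqref{eq:label}.

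In (3), $\psi_k$ is at negligible distance from $\calV$, and also from $\calB_k(W)$ for an interval $W$ of negligible length. So $W$ contains a point of $\calS_k$. By (2), the space $\calB_k(W)$ is then one-dimensional, which proves (3).

A state centered at a point of $\Lambda$ is $\delta'$-localized. Its component orthogonal to $\calV$ is therefore negligible, and the propagator preserves the norm of this component. This gives \eqref{eq:alltime}. The sum in \eqref{eq:alltime} has at most $d_k$ terms, each with negligible mass outside $\Lambda_\delta$, and the last assertion of the corollary follows. \qed

\section{The regular and irregular spectrum}

We now prove Theorem \ref{thm:percival}. The constants in Theorem \ref{thm:main} depend on the torus, but dominated convergence makes this harmless. Write $\mu(f)=\int f\,d\mu$, and let $(u_i)$ be the given basis. Put
\[
\nu_k=\frac1{d_k}\sum_i\mu_i,\qquad p_i(x)=|\inner{u_i}{\Phi_x}|^2 .
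\]
By (T2) we have $\nu_k=(1+O(\h))\nu$, $\sum_ip_i=1$ and $\mu_i=d_k\,p_i\,\nu_k$.

\subsection{The splitting}
Let $x$ lie on a Diophantine torus $\Lambda$. By Theorem \ref{thm:main}(1), the weights $p_i(x)$ are negligible except on eigenvectors whose Husimi measures tend uniformly to $m_\Lambda$. Hence $\sum_ip_i(x)F(\mu_i)\to F(m_x)$. Integrating over $\calR$ with respect to $\nu_k$, we obtain by dominated convergence
\begin{equation}\label{eq:regular}
\frac1{d_k}\sum_i\mu_i(\calR)\,F(\mu_i)\to\int_\calR F(m_x)\,d\nu(x).
\end{equation}

Given $\eta>0$, choose a continuous $f:M\to[0,1]$ with $\nu(|f-1_\calR|)<\eta$, and take $F(\mu)=\mu(1-f)$. Since $\calR$ is invariant, Birkhoff's theorem shows that the right-hand side of \eqref{eq:regular} is $\int_\calR(1-f)\,d\nu<\eta$. Replacing $f$ by $1_\calR$ on the left changes that side by at most $\nu_k(|f-1_\calR|)\le\eta+o(1)$. As $\eta$ is arbitrary,
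\begin{equation}\label{eq:split}
\frac1{d_k}\sum_i\mu_i(\calR)\,\mu_i(M\setminus\calR)\to0 .
\end{equation}
So in \eqref{eq:regular} we may replace $\mu_i(\calR)$ by the indicator function of the regular indices. This proves (2), and taking $F=1$ completes the proof of (1).

\subsection{The irregular eigenvectors}
Let $Z=M\setminus\calR$. By \eqref{eq:split} and the Stone--Weierstrass theorem, (3) will follow if we show that for every smooth real $f$
\begin{equation}\label{eq:irregular}
\frac1{d_k}\sum_i\int_Z|\mu_i(f)-m_x(f)|\,d\mu_i(x)\to0 .
\end{equation}
Let $f_T$ be the average of $f$ along the flow over $[0,T]$, and let $\eta>0$. By the hypothesis and Birkhoff's theorem, there are $T$ and a bounded continuous $g:\bbR\to\bbR$ such that
\[
\int_Z|m_x(f)-g\circ h|\,d\nu<\eta,\qquad\int_Z|f_T-g\circ h|\,d\nu<\eta .
\]
The integrand in \eqref{eq:irregular} is at most
\[
|\mu_i(f-f_T)|+\mu_i(|f_T-g\circ h|)+|\mu_i(g\circ h)-g(h(x))|+|g(h(x))-m_x(f)| .
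\]
We estimate the contributions of the four terms in turn.
\begin{itemize}
\item The first is $O(\h)$ by \eqref{eq:invariance}, since $f-f_T$ is in the range of $X$.
\item For the second, split the integral $\mu_i(|f_T-g\circ h|)$ between $Z$ and $\calR$. The two parts contribute at most $\eta+o(1)$ and, by \eqref{eq:split}, $o(1)$.
\item The third contributes $o(1)$, since $\mu_i(|h-\lambda_i|^2)=O(\h)$, where $\lambda_i$ is the eigenvalue of $u_i$.
\item The fourth contributes at most $\eta+o(1)$.
\end{itemize}
This proves \eqref{eq:irregular}, and the theorem. \qed

\section{Final comments}

Several questions are left open. The hypothesis of Theorem \ref{thm:percival}(3) belongs to classical mechanics, and it is not known to hold for typical Hamiltonians. Without it, we know that the irregular eigenvectors avoid the tori, but not how they share the rest of phase space.

We have proved polynomial separation only for the eigenvalues attached to tori. By Theorem \ref{thm:windows}, two eigenvectors with extremely close eigenvalues have asymptotically the same Husimi measure. We do not exclude such pairs in the chaotic region.

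For the Laplacian, variations of the metric only detect observables that are quadratic in the momentum. This is why Theorem \ref{thm:laplace}(2) is limited to closed orbits and graphs. It would be interesting to treat tori with caustics.

\appendix
\section{Construction of the quantum actions}

We prove Lemma \ref{lem:actions} by the usual normal form procedure (see \cite{Po} for the pseudodifferential case). The operators $C_l$ of (T1) define a star product $f\star g=\sum\h^lC_l(f,g)$ on $M$. We use two published results.
\begin{enumerate}
\item The characteristic class of $\star$ is a linear combination of $\h^{-1}[\omega]$ and $c_1(M)$ \cite{KS}.
\item Two differential star products on a symplectic manifold that have the same characteristic class are intertwined by a formal series $\mathrm{Id}+\sum_{l\ge1}\h^l\Theta_l$ of differential operators \cite{GR}.
\end{enumerate}
Take $\calU$ to be the product of $\bbT^n$ and a ball. Since $\Lambda$ is Lagrangian, $[\omega]$ vanishes on $\calU$. So does $c_1(M)$, because $TM|_\Lambda\cong T\Lambda\otimes\bbC$ is trivial. The Moyal product in the coordinates $(\phi,I)$ also has class zero. Hence $\star$ is equivalent to the Moyal product on $\calU$.

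Both products, and the equivalence, descend to the space $\mathfrak A=C^\infty(\bbT^n)[[I,\h]]$ of Taylor series along $\Lambda$. We work in $\mathfrak A$ with the Moyal product, giving $I$ degree one and $\h$ degree two. By \eqref{eq:coordinates}, the image of $h$ is
\[
H=E+\alpha\cdot I+(\text{terms of degree}\ge2).
\]
If $g$ is homogeneous of degree $m\ge2$, the derivation $D_g=\frac i\h[g,\,\cdot\,]$ raises degrees by at least $m-1$, and $D_g(\alpha\cdot I)=\pm\alpha\cdot\partial_\phi g$. So $e^{D_g}$ is an automorphism of $\mathfrak A$, and it changes $H$ by $\pm\alpha\cdot\partial_\phi g$ modulo terms of degree greater than $m$. By the Diophantine condition, we can choose $g$ so that the degree $m$ part of $e^{D_g}H$ does not depend on $\phi$.

Doing this for $m=2,3,\ldots$ gives an automorphism $\Xi$ such that $\Xi-\mathrm{Id}$ raises degrees and $\Xi H$ depends only on $(I,\h)$. In the Moyal algebra the $I_j$ commute with all such series, and $[I_i,e^{\pm i\phi_j}]=\pm\h\delta_{ij}e^{\pm i\phi_j}$ for the appropriate choice of sign in the exponent.

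Transport $\Xi^{-1}I_j$ and $\Xi^{-1}e^{\pm i\phi_j}$ back to the product $\star$. By Borel's lemma, the resulting series are the Taylor series of the symbols of observables $J_j$ and $S_j^\pm$. Their principal symbols are as stated, and the commutation relations hold modulo flat observables. \qed

\begin{thebibliography}{99}
\bibitem{Ar} V. I. Arnold, \emph{Modes and quasimodes}, Funct. Anal. Appl. 6 (1972).
\bibitem{Be} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).
\bibitem{BMS} M. Bordemann, E. Meinrenken and M. Schlichenmaier, \emph{Toeplitz quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}, Comm. Math. Phys. 165 (1994).
\bibitem{Ch1} L. Charles, \emph{Berezin--Toeplitz operators, a semi-classical approach}, Comm. Math. Phys. 239 (2003).
\bibitem{Ch2} L. Charles, \emph{Quasimodes and Bohr--Sommerfeld conditions for the Toeplitz operators}, Comm. Partial Differential Equations 28 (2003).
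\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Quasi-modes sur les vari\'et\'es riemanniennes}, Invent. Math. 43 (1977).
\bibitem{CR} M. Combescure and D. Robert, \emph{Coherent States and Applications in Mathematical Physics}, Springer, 2012.
\bibitem{DE} A. Dietlein and A. Elgart, \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Ga} J. Galkowski, \emph{Quantum ergodicity for a class of mixed systems}, J. Spectr. Theory 4 (2014).
\bibitem{Go1} S. Gomes, \emph{Percival's conjecture for the Bunimovich mushroom billiard}, Nonlinearity 31 (2018).
\bibitem{Go2} S. Gomes, \emph{Generic KAM Hamiltonians are not quantum ergodic}, Anal. PDE 16 (2023).
\bibitem{GH} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022).
\bibitem{GR} S. Gutt and J. Rawnsley, \emph{Equivalence of star products on a symplectic manifold: an introduction to Deligne's \v Cech cohomology classes}, J. Geom. Phys. 29 (1999).
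\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010).
\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{KS} A. Karabegov and M. Schlichenmaier, \emph{Identification of Berezin--Toeplitz deformation quantization}, J. Reine Angew. Math. 540 (2001).
\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.
\bibitem{La} V. F. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.
\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Birkh\"auser, 2007.
\bibitem{MO} J. Marklof and S. O'Keefe, \emph{Weyl's law and quantum ergodicity for maps with divided phase space}, Nonlinearity 18 (2005).
\bibitem{Pec} P. Pechukas, \emph{Distribution of energy eigenvalues in the irregular spectrum}, Phys. Rev. Lett. 51 (1983).
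\bibitem{Pe} I. C. Percival, \emph{Regular and irregular spectra}, J. Phys. B 6 (1973).
\bibitem{Po} G. Popov, \emph{Invariant tori, effective stability, and quasimodes with exponentially small error terms II}, Ann. Henri Poincar\'e 1 (2000).
\bibitem{Poe} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).
\bibitem{Ra} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976).
\bibitem{Ri} G. Rivi\`ere, \emph{Remarks on quantum ergodicity}, J. Mod. Dyn. 7 (2013).
\bibitem{RU} J. Rousseva and A. Uribe, \emph{Reduction and coherent states}, arXiv:2008.04406.
\bibitem{Ta} R. Taboada, \emph{Long-time propagation of coherent states in a normally hyperbolic setting}, arXiv:2602.22834.
\end{thebibliography}

\end{document}
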